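\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathcal N}
\newcommand{\Sw}{\mathcal S}
\newcommand{\Er}{\mathcal E}
\newcommand{\G}{\mathfrak G}
\newcommand{\C}{\mathbb C}
\newcommand{\Qss}{Q_{\mathrm{ss}}}
\newcommand{\Qo}{Q^{(1)}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{The undecidability of the quantum capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether the quantum capacity of a finite-dimensional memoryless channel exceeds a fixed positive rational number. It is likewise undecidable whether the capacity of a channel equals its coherent information. Both results come from a theorem about the capacity assisted by symmetric side channels: although this quantity is additive and has a single-letter formula, no algorithm approximates it to within any fixed error. The proofs rest on $\operatorname{MIP}^*=\operatorname{RE}$.
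\end{abstract}

\maketitle

\section{Introduction}

Recall that a \textbf{quantum channel} $\N$ is a completely positive, trace-preserving map between matrix algebras. It has the form $\N(\rho)=\Tr_E(V\rho V^*)$ for an isometry $V:A\to B\otimes E$, where $B$ belongs to the receiver and $E$ to the environment. The \textbf{coherent information} of $\N$ is $\Qo(\N):=\max_\rho\,(H(B)-H(E))$, the entropies being those of the marginals of $V\rho V^*$. The \textbf{quantum capacity} $Q(\N)$ is the best rate at which $\N$ reliably transmits qubits. By the Lloyd--Shor--Devetak theorem (see \cite{Dev}),
\[
Q(\N)=\sup_n\frac1n\Qo(\N^{\otimes n}).
\]
Call $\N$ \textbf{rational} if its matrix with respect to the standard matrix units has entries in $\mathbb Q(i)$. For such a channel, the formula allows one to confirm a true inequality $Q(\N)>c$ in finite time, but it offers no way to refute a false one.

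In \cite{WCP}, Wolf, Cubitt, and P\'erez-Garc\'ia asked whether asymptotic problems of this kind in quantum information theory are decidable. For the quantum capacity, there has been evidence for a negative answer. Cubitt et al.\ \cite{CEMOPS} showed that no fixed $n$ detects positive capacity, and Bhattacharyya, Mehta, and Zhao \cite{BMZ} showed that computing $Q$ is QMA-hard. Undecidability is known for other models, such as channels with memory \cite{EP}, multiple access channels with entangled senders \cite{LALS}, and an entanglement-assisted one-shot zero-error capacity \cite{BMZ}. To our knowledge, the question has remained open for $Q$ itself. Our first main result answers it:

\begin{thm*}
Fix a rational number $c>0$. There is no algorithm which, given a rational channel $\N$, decides whether $Q(\N)>c$.
\end{thm*}

A more precise statement, namely that this problem is many-one equivalent to the halting problem, appears below as Theorem \ref{main} and Corollary \ref{complete}. The same construction shows that one cannot recognize the channels for which the supremum over $n$ is unnecessary:

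\begin{thm*}
The set of rational channels $\N$ with $Q(\N)=\Qo(\N)$ is not effectively enumerable.
\end{thm*}

Our next result concerns the \textbf{symmetric side channel capacity} $\Qss$ of Smith, Smolin, and Winter \cite{SSW}. This is the capacity of a channel when one may also make free use of channels that treat the receiver and the environment alike. It is an additive upper bound for $Q$, and it is given by a formula involving a single use of the channel. That formula contains auxiliary systems of unrestricted dimension, and it turns out that this cannot be avoided:

\begin{thm*}
No algorithm approximates $\Qss$ on rational channels to within a fixed additive error. Moreover, there is a rational channel for which the supremum in the formula for $\Qss$ is not attained in any finite dimension.
\end{thm*}

Our strategy comes from the work of Arulseelan, Goldbring, and Hart on the QWEP \cite{AGH}. By $\operatorname{MIP}^*=\operatorname{RE}$ \cite{mip}, as used in \cite{GH}, one cannot enumerate upper bounds for optimization problems over matrix algebras with their traces. In \cite{AGH}, this obstruction is carried over to settings with no trace. For the Powers factors, that is done by subtracting a computable penalty which confines the variables to the centralizer of a state. Here the penalty is a combination of conditional entropies. It vanishes when the auxiliary system carries a perfect strategy for a nonlocal game, made of projections in the centralizer of the state of that system. The main task is to realize this penalty by a channel.

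To pass from $\Qss$ to $Q$, we show that many uses of one fixed two-qubit channel can stand in for an arbitrary symmetric side channel. Raising a capacity by means of a symmetric channel is the idea behind the superactivation of Smith and Yard \cite{SY}. We also use direct sums of channels as a switch, as in \cite{FW,CEMOPS}.

Two questions are not settled here. We do not treat the threshold $c=0$. We also do not determine whether $Q(\N)$ can be computed to a prescribed precision, since our proof gives no computable lower bound for $Q(\N)-c$ when this number is positive.

The proofs use only the results stated in the next section and textbook material, for which see \cite{Wilde}.

\section{Reminders on entropy, channels, and games}

All Hilbert spaces are finite-dimensional and logarithms are to base $2$. We write $CT$ for $C\otimes T$, we let $\pi_C$ be the maximally mixed state on $C$, and we set $H(C|T):=H(CT)-H(T)$. The trace norm is $\|\cdot\|_1$ and the normalized trace is $\tr$.

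\begin{fact}\label{entropy}
\
\begin{enumerate}
\item For every state $\rho$ on $CT$, we have
\[
\log\dim C-H(C|T)\geq\tfrac12\|\rho-\pi_C\otimes\rho_T\|_1^2.
\]
\item For every state on $CTW$, we have $H(C|T)+H(C|W)\geq0$.
\item For states $\rho,\sigma$ on $CT$, we have
\[
|H(C|T)_\rho-H(C|T)_\sigma|\leq4(1+\log\dim C)\|\rho-\sigma\|_1^{1/2}.
\]
\item For a state $\sum_a\kb aa\otimes\sigma_a$ on $CT$, there is a POVM $(M_a)$ on $T$ such that $\sum_a\Tr(\sigma_aM_a)\geq1-H(C|T)$.
\end{enumerate}
\end{fact}

Item (1) is Pinsker's inequality and (2) is a form of strong subadditivity. Item (3) is a weakening of the Alicki--Fannes inequality \cite{AF}; note that $\dim T$ does not appear in it. Item (4) holds because the optimal guessing probability is $2^{-H_{\min}(C|T)}$ \cite{KRS} and $0\leq H_{\min}(C|T)\leq H(C|T)$ for such states \cite{TCR}.

We will also need the decoupling theorem of \cite{ADHW} in the following form.

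\begin{fact}\label{decouple}
Let $\psi$ be a state on $KT$, where $\dim T\leq2^n$. Let $\rho$ be the result of applying a Haar random isometry $T\to(\C^2)^{\otimes n}$ to $\psi$. For $J\subseteq\{1,\ldots,n\}$, let $T_J$ consist of the qubits indexed by $J$. Then
\[
\mathbb E\,\|\rho_{KT_J}-\psi_K\otimes\rho_{T_J}\|_1^2\leq2\dim(K)\,2^{2|J|-n}.
\]
\end{fact}

\begin{defn}\label{qss}
Let $\N$ be a channel with isometry $V:A\to BE$. Given a state on a system containing $A$ and $T$, apply $V$ and set
\[
\Delta_\N(T):=H(B|T)-H(E|T)=H(BT)-H(ET).
\]
We define
\[
\Qss(\N):=\sup\tfrac12\big(\Delta_\N(T)+\Delta_\N(W)\big),
\]
where the supremum is over all finite-dimensional $T,W$ and all states on $ATW$.
\end{defn}

If $R$ purifies the state, then $\Delta_\N(W)=-\Delta_\N(RT)$, and this substitution gives the formula of \cite{SSW}. We will not need its operational meaning. The following lemma is also from \cite{SSW}; we include the short proof.

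\begin{lem}\label{additive}
We have $\Qss(\N\otimes\N')=\Qss(\N)+\Qss(\N')$ and $Q(\N)\leq\Qss(\N)$.
\end{lem}

\begin{proof}
Product states give ``$\geq$'' in the first assertion. For the other direction, adding and subtracting $H(EB'T)$ and $H(BE'W)$ gives
\begin{align*}
\Delta_{\N\otimes\N'}(T)&=\Delta_\N(B'T)+\Delta_{\N'}(ET),\\
\Delta_{\N\otimes\N'}(W)&=\Delta_\N(E'W)+\Delta_{\N'}(BW).
\end{align*}
The systems $B'T$ and $E'W$ are disjoint, as are $ET$ and $BW$. Hence the two lines sum to at most $2\Qss(\N)+2\Qss(\N')$. Taking $T$ and $W$ trivial now gives $\Qo(\N^{\otimes n})\leq\Qss(\N^{\otimes n})=n\Qss(\N)$.
\end{proof}

All of our channels will be described in the following way. Suppose that $K_\kappa:A\to B_\kappa E_\kappa$ are finitely many operators with $\sum_\kappa K_\kappa^*K_\kappa=1$. Their sum is an isometry from $A$ into $(\bigoplus_\kappa B_\kappa)\otimes(\bigoplus_\kappa E_\kappa)$. We say that the resulting channel \textbf{announces} $\kappa$, \textbf{delivers} $B_\kappa$, and \textbf{leaks} $E_\kappa$. The marginals on $BT$ and $ET$ are block diagonal, and in both of them the block $\kappa$ has weight $r_\kappa:=\Tr(K_\kappa\rho K_\kappa^*)$. Consequently,
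\begin{equation}\label{branch}
\Delta_\N(T)=\sum_\kappa r_\kappa\big(H(B_\kappa|T)-H(E_\kappa|T)\big),
\end{equation}
where the term indexed by $\kappa$ is evaluated in the state $K_\kappa\rho K_\kappa^*/r_\kappa$. Here and below, terms of weight zero are omitted.

Two special cases will be used. The \textbf{flagged mixture} of channels $\N_i$ with a common input and with probabilities $t_i$ has $K_i=\sqrt{t_i}V_i$. It satisfies $\Delta=\sum_it_i\Delta_{\N_i}$. The \textbf{direct sum} $\N\oplus\N'$ has input $A\oplus A'$; it measures and announces the summand, and then applies the corresponding isometry. By \eqref{branch},
\begin{equation}\label{sum}
\Qss(\N\oplus\N')=\max(\Qss(\N),\Qss(\N')),
\end{equation}
and the same identity holds for $\Qo$.

Finally, a \textbf{game} $\G$ consists of finite sets $X$ of questions and $Y$ of answers, a rational probability distribution $\mu$ on $X^2$, and a rule which accepts or rejects each $(x,y,a,b)\in X^2\times Y^2$. Let $F$ be the set of rejected quadruples with $\mu(x,y)>0$. A \textbf{strategy} consists of a unit vector $\xi\in H_1\otimes H_2$ and POVMs $(L^x_a)_a$ on $H_1$ and $(M^y_b)_b$ on $H_2$. It loses with probability
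\[
\sum_{(x,y,a,b)\in F}\mu(x,y)\langle\xi,(L^x_a\otimes M^y_b)\xi\rangle.
\]
The supremum of the winning probabilities is $\val^*(\G)$.

Call $\G$ \textbf{tracially winnable} if, for every $\eta>0$, some matrix algebra contains projection-valued measures $(P^x_a)_a$, for $x\in X$, such that $\tr(P^x_aP^y_b)\leq\eta$ for all $(x,y,a,b)\in F$. By \cite[Theorem 3.6]{KPS}, this says exactly that the synchronous value of $\G$ is $1$.

\begin{fact}\label{games}
\
\begin{enumerate}
\item There is a computable map $\mathbf M\mapsto\G_{\mathbf M}$ from Turing machines to games such that $\G_{\mathbf M}$ is tracially winnable if $\mathbf M$ halts and $\val^*(\G_{\mathbf M})\leq\frac12$ otherwise.
\item There is a tracially winnable game for which no strategy wins with probability $1$.
\end{enumerate}
\end{fact}

Item (1) is $\operatorname{MIP}^*=\operatorname{RE}$ \cite{mip}, in the form recorded in \cite[Section 3]{GH}. Item (2) is proved in \cite{KPS}, building on work of Slofstra.

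\section{The uncomputability of $\Qss$}

Our aim in this section is the following theorem.

\begin{thm}\label{gap}
Given a game $\G$ and a rational $c>0$, one can compute a rational channel $\N$ and a rational $\epsilon>0$ such that:
\begin{enumerate}
\item if $\G$ is tracially winnable, then $\Qss(\N)=c+\epsilon$;
\item if $\val^*(\G)\leq\frac12$, then $\Qss(\N)\leq c-\epsilon$.
\end{enumerate}
\end{thm}

We first express the game by two penalties, and then construct a channel for each of them.

Fix $\G$. Let $A_0$ have the orthonormal basis consisting of the vectors $\ket{x,a}$ for $(x,a)\in X\times Y$ and $\ket f$ for $f\in F$. Set $d:=\dim A_0$. Let $p_{x,a}$ and $p_f$ be the corresponding rank one projections, and set $p_x:=\sum_ap_{x,a}$ and $C_x:=p_xA_0$. Let $\mathcal H$ be the following list of self-adjoint operators on $A_0$:
\begin{enumerate}
\item[(R1)] $p_x-p_y$, for $x,y\in X$;
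\item[(R2)] $p_{x,a}+p_{y,b}+p_f-p_y$, for $f=(x,y,a,b)\in F$;
\item[(R3)] the real and imaginary parts of $\kb{x,a}{x,b}$, for $x\in X$ and $a\neq b$.
\end{enumerate}

\begin{defn}
Let $\rho$ be a state on $A_0T$. For an operator $h$ on $A_0$, set $\rho_T(h):=\Tr_{A_0}((h\otimes1)\rho)$. Set $q_x:=\Tr\rho_T(p_x)$, and let $\rho^x:=(p_x\otimes1)\rho(p_x\otimes1)/q_x$, a state on $C_xT$. The two \textbf{penalties} are
\[
\delta(T):=\sum_{h\in\mathcal H}\|\rho_T(h)\|_1,\qquad
\gamma(T):=\sum_{x\in X}q_xH(C_x|T)_{\rho^x}.
\]
For a state on a larger system, these are computed from its marginal on $A_0T$.
\end{defn}

To see the point of this definition, suppose that both penalties vanish. Then the operators $\rho_T(p_{x,a})$, for $a\in Y$, are orthogonal and add up to an operator $\sigma$ that does not depend on $x$. Their support projections therefore lie in the centralizer of $\sigma$, and (R2) forces these projections to obey the rules of the game. The next two lemmas make this quantitative.

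\begin{lem}\label{completeness}
If $\G$ is tracially winnable, then there are states on $A_0TW$, for varying $T$ and $W$, such that $\gamma(T)=\gamma(W)=0$ and $\delta(T)=\delta(W)$ is arbitrarily small.
\end{lem}

\begin{proof}
Take projections $P^x_a\in M_D(\C)$ witnessing the hypothesis for a given $\eta$. Define positive matrices
\[
s_{x,a}:=\tfrac1DP^x_a,\qquad
s_f:=\tfrac1D(1-P^x_a)(1-P^y_b)(1-P^x_a)\quad(f=(x,y,a,b)).
\]
Let $i$ range over the indices of the basis of $A_0$, and set $z:=\sum_i\Tr s_i\geq1$. With $T=W=\C^D$, put
\[
\rho:=\frac1z\sum_{i:\,s_i\neq0}p_i\otimes\frac{s_i\otimes s_i}{\Tr s_i}.
\]
This state is symmetric in $T$ and $W$, and $\rho_T(p_i)=s_i/z$. Each $\rho^x$ is diagonal on $C_x$, and the $s_{x,a}$, for $a\in Y$, have orthogonal supports. Hence $\gamma(T)=0$.

We have $\rho_T(h)=0$ for $h$ as in (R1) or (R3). For $h$ as in (R2), write $P=P^x_a$ and $P'=P^y_b$. Then
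\[
zD\,\rho_T(h)=P'-(1-P)P'(1-P)=PP'+(1-P)P'P.
\]
By the Cauchy--Schwarz inequality, $\|\rho_T(h)\|_1\leq2\tr(PP')^{1/2}\leq2\sqrt\eta$.
\end{proof}

\begin{lem}\label{soundness}
There is a constant $\beta$, computable from $d$, with the following property. If $0\leq\eta\leq\frac1{4d}$ and some state on $A_0T$ has $\delta(T)\leq\eta$ and $\gamma(T)\leq\eta$, then $\G$ has a strategy that loses with probability at most $\beta\sqrt\eta$.
\end{lem}

\begin{proof}
All implied constants in this proof are explicit functions of $d$. Set $\sigma_{x,a}:=\rho_T(p_{x,a})$ and $\sigma_x:=\rho_T(p_x)$.

Fix $x\in X$. By (R1), we have $q_y\leq q_x+\eta$ for all $y$. By (R2), we then have $\Tr\rho_T(p_f)\leq q_x+2\eta$ for all $f$. Since $\rho$ is a state, it follows that $1\leq d(q_x+2\eta)$, and so $q_x\geq\frac1{2d}$.

\medskip
\noindent\textbf{Claim:} There are POVMs $(M^y_b)_b$ on $T$ such that $\Tr(\sigma_{x,a}M^y_b)=O(\sqrt\eta)$ for all $(x,y,a,b)\in F$.

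\medskip
\noindent\textbf{Proof of Claim:} By (R3), the state $\rho^y$ is within $O(\eta)$ in trace norm of $\bar\rho^y:=q_y^{-1}\sum_bp_{y,b}\otimes\sigma_{y,b}$. Fact \ref{entropy}(3) gives
\[
\sum_yq_yH(C_y|T)_{\bar\rho^y}\leq\gamma(T)+O(\sqrt\eta)\leq O(\sqrt\eta).
\]
Applying Fact \ref{entropy}(4) to each $\bar\rho^y$, we find POVMs $(M^y_b)_b$ with
\[
\sum_{y,b}\Tr\big((\sigma_y-\sigma_{y,b})M^y_b\big)=O(\sqrt\eta).
\]
Every term of this sum is nonnegative. If $f=(x,y,a,b)\in F$, then (R2) and the positivity of $\rho_T(p_f)$ give
\[
\Tr(\sigma_{x,a}M^y_b)\leq\Tr\big((\sigma_y-\sigma_{y,b})M^y_b\big)+\eta=O(\sqrt\eta).
\]
This proves the claim.

\medskip
Since $\sum_a\sigma_{x,a}=\sigma_x$, there is a POVM $(L^x_a)_a$ on $T$ with $\sigma_x^{1/2}L^x_a\sigma_x^{1/2}=\sigma_{x,a}$. Let $\xi_x:=(\sigma_x/q_x)^{1/2}$, a unit vector in the space $\overline T\otimes T$ of Hilbert--Schmidt operators on $T$. Fix $x_0\in X$ and put $\xi:=\xi_{x_0}$. By the Powers--St\o rmer inequality and (R1),
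\[
\|\xi_x-\xi\|_2^2\leq\|\sigma_x/q_x-\sigma_{x_0}/q_{x_0}\|_1\leq4d\eta.
\]
Consider the strategy with vector $\xi$ in which the first player multiplies on the right by $L^x_a$ and the second multiplies on the left by $M^y_b$. For $(x,y,a,b)\in F$, the probability of the answers $a,b$ to the questions $x,y$ is
\begin{align*}
\Tr(\xi M^y_b\xi L^x_a)&\leq\Tr(\xi_xM^y_b\xi_xL^x_a)+2\|\xi_x-\xi\|_2\\
&=q_x^{-1}\Tr(\sigma_{x,a}M^y_b)+2\|\xi_x-\xi\|_2=O(\sqrt\eta).
\end{align*}
As $|F|\leq d$, the lemma follows.
\end{proof}

We now turn the penalties into channels. Let $m\geq d$ be a power of $2$, and set
\[
G:=\C^m\otimes\C^2,\qquad A:=A_0\otimes G.
\]
Call a state on $AT$ or $ATW$ \textbf{padded} if it is the tensor product of $\pi_G$ with a state on the remaining factors.

\begin{lem}\label{test}
One can compute a rational channel $\N_1$ with input $A$ and a rational $\theta>0$ such that, for every state on $AT$,
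\[
\Delta_{\N_1}(T)\leq1-\tfrac12(\theta\,\delta(T))^2,
\]
while for every padded state, $\Delta_{\N_1}(T)\geq1-8\sqrt{\theta\,\delta(T)}$.
\end{lem}

\begin{proof}
For $v,w\in A_0\otimes\C^m$, define $K_{v,w}:A\to\C^2$ by
\[
K_{v,w}:=\kb0{v,0}+\kb1{w,1}.
\]
With $Z:=\kb00-\kb11$, direct calculation gives
\begin{align}
K_{v,w}^*K_{v,w}+K_{w,v}^*K_{w,v}&=(\kb vv+\kb ww)\otimes1,\label{plus}\\
K_{v,w}^*ZK_{v,w}-K_{w,v}^*ZK_{w,v}&=(\kb vv-\kb ww)\otimes1.\label{minus}
\end{align}

For $h\in\mathcal H$, put $h_\pm:=(h\pm1)/2$, so that $h_+^2-h_-^2=h$. Number the basis of $A_0$ by $1,\ldots,d$. For each of the $m^2$ tensor products $g$ of Pauli matrices on $\C^m$, set
\[
v_{h,g}:=\sum_{i=1}^dh_+\ket i\otimes g\ket i,\qquad
w_{h,g}:=\sum_{i=1}^dh_-\ket i\otimes g\ket i.
\]
The partial trace of $\kb{v_{h,g}}{v_{h,g}}$ over $\C^m$ is $h_+^2$. Averaging over the Pauli matrices therefore gives
\begin{equation}\label{twirl}
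\sum_g\kb{v_{h,g}}{v_{h,g}}=m\,h_+^2\otimes1.
\end{equation}
The same statements hold for $w_{h,g}$ and $h_-^2$.

Choose a rational $\lambda>0$ with $\lambda m\sum_h(h_+^2+h_-^2)\leq1$, and set $\theta:=\lambda m$. By completing squares, write
\[
1-\theta\sum_h(h_+^2+h_-^2)\otimes1=\sum_j\lambda_j\kb{u_j}{u_j}
\]
on $A_0\otimes\C^m$, where the $\lambda_j$ are positive rationals and the $u_j$ have entries in $\mathbb Q(i)$. Let $(K_\kappa)$ be the family consisting of
\[
\sqrt\lambda\,K_{v_{h,g},w_{h,g}},\qquad
\sqrt\lambda\,K_{w_{h,g},v_{h,g}},\qquad
\sqrt{\lambda_j}\,K_{u_j,u_j},
\]
for all $h$, $g$, and $j$. By \eqref{plus} and \eqref{twirl}, $\sum_\kappa K_\kappa^*K_\kappa=1$. Let $\N_1$ announce $\kappa$, deliver the qubit $C=\C^2$, and leak nothing else. This channel is rational.

Given a state $\rho$ on $AT$, set $\omega_\kappa:=K_\kappa\rho K_\kappa^*$ and
\[
\nu:=\sum_\kappa\|\omega_\kappa-\pi_C\otimes\Tr_C\omega_\kappa\|_1.
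\]
By \eqref{branch}, $\Delta_{\N_1}(T)$ is the entropy of $C$ conditioned on $T$ and on a classical register holding $\kappa$. Fact \ref{entropy}(1) and (3) thus give
\[
\tfrac12\nu^2\leq1-\Delta_{\N_1}(T)\leq8\sqrt\nu.
\]
It remains to show that $\nu\geq\theta\,\delta(T)$, with equality for padded states.

Since $\Tr(Z\pi_C)=0$, the term of $\nu$ indexed by $\kappa$ is at least
\[
\|\Tr_C((Z\otimes1)\omega_\kappa)\|_1=\|\Tr_A((K_\kappa^*ZK_\kappa\otimes1)\rho)\|_1.
\]
Fix $h$. By \eqref{minus} and \eqref{twirl}, a signed sum of the $2m^2$ operators $K_\kappa^*ZK_\kappa$ associated with $h$ equals $\theta\,h\otimes1_G$. The corresponding terms of $\nu$ therefore add up to at least $\theta\|\rho_T(h)\|_1$. Summing over $h$ gives $\nu\geq\theta\,\delta(T)$.

Now suppose that $\rho$ is padded. The operators $K_{u_j,u_j}$ then contribute nothing to $\nu$. For $K_\kappa=\sqrt\lambda\,K_{v_{h,g},w_{h,g}}$, we have
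\[
\omega_\kappa=\frac\lambda{2m}\big(\kb00\otimes\rho_T(h_+^2)+\kb11\otimes\rho_T(h_-^2)\big),
\]
which contributes $\frac\lambda{2m}\|\rho_T(h)\|_1$. The contribution is the same when $v_{h,g}$ and $w_{h,g}$ are interchanged. Hence $\nu=\theta\,\delta(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Choose $m$ as above and large enough that $\log(2m)\geq2c$. Set $r:=1+\log(2m)$, an integer. Take $\N_1$ and $\theta$ from Lemma \ref{test}.

Let $\N_2$ be the channel which measures the projections $p_x$ and $p_f$ on $A_0$, announces the outcome, delivers $G$, and leaks the range of the observed projection. The range of $p_f$ is one-dimensional, so \eqref{branch} gives
\[
\Delta_{\N_2}(T)\leq\log(2m)-\gamma(T),
\]
with equality for padded states. Let $\N_0$ measure $A$ in its standard basis and announce the outcome, so that $\Delta_{\N_0}=0$.

For a rational $t\in(0,\frac12]$ to be chosen below, let $\N$ be the flagged mixture of $\N_1,\N_2,\N_0$ with probabilities $t,t,1-2t$. Then every state on $ATW$ satisfies
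\begin{equation}\label{penalty}
\Delta_\N(T)+\Delta_\N(W)\leq t(2r-e),
\end{equation}
where
\[
e:=\tfrac12(\theta\,\delta(T))^2+\tfrac12(\theta\,\delta(W))^2+\big(\gamma(T)+\gamma(W)\big).
\]
Applying Fact \ref{entropy}(2) to the state conditioned on each $x$, we see that $\gamma(T)+\gamma(W)\geq0$. Thus all three summands of $e$ are nonnegative, and $\Qss(\N)\leq tr$.

If $\G$ is tracially winnable, pad the states given by Lemma \ref{completeness}. For these states, $\Delta_{\N_2}(T)=\Delta_{\N_2}(W)=\log(2m)$, while $\Delta_{\N_1}(T)=\Delta_{\N_1}(W)$ is arbitrarily close to $1$. Hence $\Qss(\N)=tr$.

Next, compute a rational $\eta\in(0,\frac1{4d}]$ with $\beta\sqrt\eta<\frac12$, and set
\[
\epsilon_0:=\min(\eta/2,\ \theta^2\eta^2/8).
\]
Suppose that some state has $e<4\epsilon_0$. Interchanging $T$ and $W$ if necessary, we have $\gamma(T)<2\epsilon_0\leq\eta$. We also have $(\theta\,\delta(T))^2<8\epsilon_0$, so $\delta(T)\leq\eta$. Lemma \ref{soundness} then gives $\val^*(\G)>\frac12$. Consequently, if $\val^*(\G)\leq\frac12$, then \eqref{penalty} yields $\Qss(\N)\leq t(r-2\epsilon_0)$.

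Finally, take $t:=c/(r-\epsilon_0)$, which is at most $\frac12$, and $\epsilon:=t\epsilon_0$. Then $tr=c+\epsilon$ and $t(r-2\epsilon_0)=c-\epsilon$, as required.
\end{proof}

The third theorem of the introduction consists of the next two corollaries.

\begin{cor}
For no $K>0$ is there an algorithm which approximates $\Qss$ on rational channels to within $K$.
\end{cor}

\begin{proof}
Suppose that there were such an algorithm. Given a Turing machine $\mathbf M$, apply Theorem \ref{gap} to $\G_{\mathbf M}$ with $c=1$, and compute an integer $k$ with $k\epsilon>K$. By Lemma \ref{additive}, $\Qss(\N^{\otimes k})$ is greater than $k+K$ if $\mathbf M$ halts and is less than $k-K$ otherwise. The algorithm would thus solve the halting problem.
\end{proof}

\begin{cor}
There is a rational channel for which the supremum in Definition \ref{qss} is not attained.
\end{cor}

\begin{proof}
Apply the construction to the game of Fact \ref{games}(2), so that $\Qss(\N)=tr$. By \eqref{penalty}, a state attaining this value would have $e=0$. After possibly interchanging $T$ and $W$, it would satisfy $\delta(T)=0$ and $\gamma(T)\leq0$. Lemma \ref{soundness} with $\eta=0$ would then produce a strategy that wins with probability $1$.
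\end{proof}

\section{The undecidability of $Q$}

We now remove the free side channel. Let $\Sw$ be the \textbf{random swap channel}: its input is a pair of qubits, it announces a fair coin toss, and according to the result it delivers one of the qubits and leaks the other. By \eqref{branch}, $\Delta_\Sw(T)=0$ for every state. Hence $\Qo(\Sw)=\Qss(\Sw)=0$.

\begin{prop}\label{swap}
For every channel $\N$, we have
\[
\liminf_{n\to\infty}\Qo(\N\otimes\Sw^{\otimes n})\geq\Qss(\N).
\]
\end{prop}

\begin{proof}
Fix a state on $ATW$ and a unit vector $\psi\in ATWR$ purifying it. For large $n$, take isometries $u:T\to(\C^2)^{\otimes n}$ and $v:W\to(\C^2)^{\otimes n}$, and write $T_J$ and $W_J$ for the qubits indexed by $J$ in the two ranges. Starting from $(u\otimes v)\psi$, feed $A$ into $\N$ and feed the $i$th qubits of the two ranges into the $i$th copy of $\Sw$. The coin tosses select a uniformly random set $J$ such that $T_JW_{J^c}$ is delivered and $T_{J^c}W_J$ is leaked. Therefore
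\begin{align}
\Qo(\N\otimes\Sw^{\otimes n})&\geq2^{-n}\sum_J\big(H(BT_JW_{J^c})-H(ET_{J^c}W_J)\big)\notag\\
&=2^{-n}\sum_J\Delta_\N(T_JW_{J^c}),\label{average}
\end{align}
where we replaced $J$ by $J^c$ in the subtracted terms.

Call $J$ \textbf{small} if $|J|\leq n/2-n^{1/4}$. By the central limit theorem, the proportion of small sets tends to $\frac12$. Let $\alpha_J$ be the trace norm distance between the marginal of $u\psi$ on $(AWR)T_J$ and the product of its marginals on $AWR$ and $T_J$. Define $\alpha'_J$ in the same way using $v\psi$, $ATR$, and $W_J$. By Fact \ref{decouple}, we may choose $u$ and $v$ for each $n$ so that the average of $\alpha_J+\alpha_J'$ over the small sets tends to $0$.

By Uhlmann's theorem, there are an isometry $\hat u:T_{J^c}\to TT'$ and a unit vector $\chi\in T'T_J$ with $\|\hat uu\psi-\psi\otimes\chi\|\leq\sqrt{\alpha_J}$. Choose $\hat v:W_{J^c}\to WW'$ and $\chi'\in W'W_J$ similarly. Since $\hat uu$ and $\hat vv$ are isometries acting on different factors,
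\[
\|(\hat uu\otimes\hat vv)\psi-\psi\otimes\chi\otimes\chi'\|\leq\sqrt{\alpha_J}+\sqrt{\alpha'_J}.
\]
Local isometries do not change entropies. In the state $\psi\otimes\chi\otimes\chi'$, we have
\[
\Delta_\N(TT'W_J)=\Delta_\N(T)_\psi,\qquad\Delta_\N(T_JWW')=\Delta_\N(W)_\psi.
\]
Fact \ref{entropy}(3) now shows that both
\[
|\Delta_\N(T_{J^c}W_J)-\Delta_\N(T)_\psi|\quad\text{and}\quad|\Delta_\N(T_JW_{J^c})-\Delta_\N(W)_\psi|
\]
are at most a constant multiple of $(\alpha_J+\alpha'_J)^{1/4}$, where the constant depends only on $\dim B$ and $\dim E$. By concavity, the average of these errors over the small sets tends to $0$.

The sets $J$ for which neither $J$ nor $J^c$ is small form a vanishing proportion, and $|\Delta_\N|\leq\log\dim B+\log\dim E$. It follows that the right-hand side of \eqref{average} tends to $\frac12(\Delta_\N(T)_\psi+\Delta_\N(W)_\psi)$. Since the state was arbitrary, we are done.
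\end{proof}

Given a rational $c>0$, let $k:=\lceil c\rceil$. Let $\Er_c$ be the erasure channel which delivers its $k$ input qubits with probability $\frac12(1+c/k)$, leaks them otherwise, and announces which occurred. By \eqref{branch}, $\Delta_{\Er_c}(T)=\frac ckH(A|T)\leq c$. Equality holds when $T$ is trivial and the input is maximally mixed. Hence $\Qo(\Er_c)=\Qss(\Er_c)=c$. For any channel $\N$, set
\[
\N^\sharp:=(\N\oplus\Er_c)\otimes\Sw,
\]
which is rational whenever $\N$ is.

\begin{prop}\label{switch}
If $\Qss(\N)\leq c$, then $Q(\N^\sharp)=\Qo(\N^\sharp)=c$. If $\Qss(\N)>c$, then $Q(\N^\sharp)>c$.
\end{prop}

\begin{proof}
Using the summand $\Er_c$, we see that $\Qo(\N^\sharp)\geq c$. By Lemma \ref{additive} and \eqref{sum},
\[
Q(\N^\sharp)\leq\Qss(\N^\sharp)=\max(\Qss(\N),c).
\]
This proves the first assertion.

If $\Qss(\N)>c$, Proposition \ref{swap} provides $n$ with $\Qo(\N\otimes\Sw^{\otimes n})>c$. In $n$ uses of $\N^\sharp$, select the summand $\N$ once and the summand $\Er_c$ the remaining $n-1$ times. All $n$ copies of $\Sw$ are available to assist the single copy of $\N$, so
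\[
\Qo\big((\N^\sharp)^{\otimes n}\big)\geq\Qo(\N\otimes\Sw^{\otimes n})+(n-1)c>nc.
\]
Hence $Q(\N^\sharp)>c$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Fix a rational $c>0$. There is a computable map $\mathbf M\mapsto\N_{\mathbf M}^\sharp$ from Turing machines to rational channels such that:
\begin{enumerate}
\item if $\mathbf M$ halts, then $Q(\N_{\mathbf M}^\sharp)>c$;
\item if $\mathbf M$ does not halt, then $Q(\N_{\mathbf M}^\sharp)=\Qo(\N_{\mathbf M}^\sharp)=c$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\N_{\mathbf M}$ be the channel that Theorem \ref{gap} associates with $c$ and the game $\G_{\mathbf M}$ of Fact \ref{games}(1). Then $\Qss(\N_{\mathbf M})>c$ if $\mathbf M$ halts and $\Qss(\N_{\mathbf M})<c$ otherwise. Now apply Proposition \ref{switch}.
\end{proof}

Note that $\Qo(\N)$ is a computable real, uniformly in the rational channel $\N$, since it is the maximum of a computable function over the states of a matrix algebra. The set $\{\N:Q(\N)>c\}$ is therefore effectively enumerable, and we obtain:

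\begin{cor}\label{complete}
For each rational $c>0$, the set of rational channels with $Q(\N)>c$ is many-one equivalent to the halting problem. In particular, the set of rational channels with $Q(\N)\leq c$ is not effectively enumerable.
\end{cor}

We finish with the second theorem of the introduction.

\begin{cor}
The set of rational channels with $Q(\N)=\Qo(\N)$ is not effectively enumerable.
\end{cor}

\begin{proof}
We claim that $\mathbf M$ does not halt if and only if
\[
\Qo(\N_{\mathbf M}\otimes\Sw)<c\quad\text{and}\quad Q(\N_{\mathbf M}^\sharp)=\Qo(\N_{\mathbf M}^\sharp).
\]
If $\mathbf M$ does not halt, the first condition holds because $\Qo(\N_{\mathbf M}\otimes\Sw)\leq\Qss(\N_{\mathbf M})<c$, and the second holds by Theorem \ref{main}.

Conversely, suppose that both conditions hold. The channel $\N_{\mathbf M}^\sharp$ is the direct sum of $\N_{\mathbf M}\otimes\Sw$ and $\Er_c\otimes\Sw$, and the latter has coherent information $c$. The first condition and the version of \eqref{sum} for $\Qo$ give $\Qo(\N_{\mathbf M}^\sharp)=c$. The second condition then gives $Q(\N_{\mathbf M}^\sharp)=c$, so $\mathbf M$ does not halt.

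The machines satisfying the first condition can be effectively enumerated. If the set in the statement were effectively enumerable, the same would be true of the non-halting machines, which is a contradiction.
\end{proof}

\end{document}
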